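# The pointwise rate of multivariate isotonic least squares

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $d\ge2$ and $Y_i=f(X_i)+\xi_i$ for $i\le n$, where $f$ is coordinatewise nondecreasing. The $X_i$ are i.i.d. uniform on $[0,1]^d$. The errors are i.i.d., independent of the design, centred and nondegenerate, with $\mathbb Ee^{c|\xi|}<\infty$ for some $c>0$.

Let $\hat\theta$ be the isotonic least squares estimator (LSE). Set $\hat f(x)=\max\{\hat\theta_i:X_i\le x\}$, or $\min_i\hat\theta_i$ if this set is empty. We determine how fast $\hat f$ converges at a point.

**Previous results.** For $d=1$ the rate is $n^{-1/3}$ [4]. For $d\ge2$, the worst-case $L_2$ error of the LSE over bounded monotone functions is $n^{-1/(2d)}$ up to logarithms [5, 11, 12].

Pointwise theory has concentrated on *block estimators*, which restrict the min–max formula for the LSE to rectangles (Fokianos, Leucht and Neumann [10]; Deng and Zhang [8]). Han and Zhang [13] proved that the max–min block estimator converges at rate $n^{-1/(d+2)}$ where all partial derivatives are positive, and that this rate is locally minimax. They remark that a limit theory for the LSE is hard to expect, because the class of upper sets is too large. Bagchi and Dhar [3] propose a limit theorem based on a multivariate convex-minorant representation, which we neither use nor verify. To our knowledge the pointwise exponent of the LSE has remained open.

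We assume that at $x_*\in(0,1)^d$, for some $\beta\in(1,2]$ and $a\in(0,\infty)^d$,
$$|f(x)-f(x_*)-a\cdot(x-x_*)|\le L|x-x_*|^\beta\quad\text{for all }x.\tag{1}$$
Put
$$\alpha=\frac1d\min\Big\{\frac\beta2,\ \frac{d+1}6\Big\}.$$

**Theorem.** Fix $\varepsilon'>0$.

**(a)** Under (1), $\mathbb P(|\hat f(x_*)-f(x_*)|>n^{-\alpha+\varepsilon'})=O(n^{-k})$ for every $k$. The same holds for the supremum over a compact subset of $(0,1)^d$ near which (1) holds with uniform constants.

**(b)** If (1) holds with $\beta>(d+1)/3$ and the errors are Gaussian, then $\mathbb P(|\hat f(x_*)-f(x_*)|\ge n^{-\alpha-\varepsilon'})\to1$.

**(c)** If $\beta<\min\{2,(d+1)/3\}$, the conclusion of (b) holds for some $f$ satisfying (1).

**(d)** If $d\ge5$ and $f$ is bounded, and is $C^{1,1}$ with positive partial derivatives near a closed interior ball, then with probability tending to one the average of $|\hat f-f|$ over the design points in that ball is at least $n^{-1/d-\varepsilon'}$.

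For smooth $f$ the exponents are as follows.

| | $d=2$ | $d=3$ | $d=4$ | $d\ge5$ |
|---|---|---|---|---|
| LSE, known $L_2$ bound | $1/4$ | $1/6$ | $1/8$ | $1/(2d)$ |
| Block estimator, pointwise | $1/4$ | $1/5$ | $1/6$ | $1/(d+2)$ |
| **LSE, pointwise** | $1/4$ | $2/9$ | $5/24$ | $1/d$ |

Thus for $d\ge3$ and $\beta>2d/(d+2)$, the LSE is polynomially faster than the block estimator, and $n^{1/(d+2)}(\hat f(x_*)-f(x_*))\to0$ in probability. This is compatible with local minimax bounds, which allow nonsmooth perturbations of $f$. For $\beta<2d/(d+2)$ the LSE can be polynomially slower. We do not determine subpolynomial factors or a limit law, and the lower bound (d) is an average bound.

**Method.** The starting point is the idea of Deng and Zhang [8]: monotonicity bounds a fitted value from each side by a one-sided block average, and block averages concentrate. We apply it first to the data, which gives the rate $n^{-1/(2d)}$. We then apply it to *the fitted values themselves*, using thin blocks parallel to the level sets. Thin blocks require the level sets to be flat. We prove this by induction on scales, showing that they approximately solve a Poisson equation.

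The induction borrows the compactness method of Avellaneda and Lin [2], Simon's blow-up argument [16], and the axiomatic derivation of an equation in [1]. The resulting roughness exponent $(5-d)/3$ is the Flory exponent of a $(d-1)$-dimensional random-field interface. Dembin, Elboim and Peled [7] proved it for surfaces with a quadratic elastic energy. Our problem has no elastic term, so its stiffness has to be derived.

## 2. Preliminaries

An event is *overwhelming* if it fails with probability at most $n^Ce^{-\log^4n}$. The notation $\tilde O$ hides powers of $\log n$. We use outer probability where necessary.

Let $D=d-1$ and $\Pi=\{x\in\mathbb R^d:\sum_jx_j=0\}$. Write $z=x+s\mathbf 1=(x,s)$ with $x\in\Pi$, and normalize $dx$ so that $dz=dx\,ds$. Let $\mathbb B_r$ be the centred ball of radius $r$ in $\Pi$. Cubes and boxes in $\mathbb R^d$ are axis-parallel.

The boundary of a nonempty proper upper set $U$ is the graph of its *height* $u(x)=\inf\{s:(x,s)\in U\}$, which is 1-Lipschitz. A set that agrees locally with upper sets is an upper set, as one sees along increasing segments.

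We use two standard facts about the isotonic fit $\hat y$ of data $y$ on a finite poset [15].

* The set $\{\hat y>t\}$ is the smallest upper set $U$ maximizing $\sum_U(y-t)$.
* The map $y\mapsto\hat y$ preserves order and sums, and commutes with adding constants.

Hence changing one response by $h$ changes the fit by $|h|$ in $\ell_1$. Inserting an observation changes the other fitted values by at most $2\max|y|$ in $\ell_1$: first give it a response that extends the old fit monotonically, then change that response.

Let $\omega$ be a locally finite set of points with marks $\xi_z$. An upper set $U$ is a *solution with drift $g$* in an open set $\mathcal O$ if
$$\sum_{z\in\omega}(\xi_z+g(z))(1_{U'}-1_U)(z)\le0$$
for every upper set $U'$ with $U'\triangle U$ relatively compact in $\mathcal O$.

**Comparison principle.** Let $U,V$ be solutions in $\mathcal O$ with heights $u,v$ and drifts $g,g'$. Let $A=V\setminus U$, or let $A=(V\setminus U)\cap(O\times\mathbb R)$ for a closed ball $O$ with $u<v$ on $\partial O$. If $A$ is relatively compact in $\mathcal O$ and meets $\omega$, then $g\le g'$ somewhere in $A$.

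Indeed, $U\cup A$ and $V\setminus A$ are upper sets, so $\sum_A(\xi+g)\le0\le\sum_A(\xi+g')$. Note also that if $u(x)-v(x)>h$, then $V\setminus U$ contains a cube of side $h$ with its diagonal over $x$.

All Poisson processes below carry i.i.d. marks distributed as $\xi$. Put $Z(A)=|\sum_A\xi|+|\#A-\mathbb E\#A|$, where $\#A$ counts the points in $A$. For a fixed set $A$, Bernstein's inequality gives
$$\mathbb P\big(Z(A)>C(\sqrt{y\,\mathbb E\#A}+y)\big)\le4e^{-y}.\tag{2}$$
The next estimate is of a known type [9, 11].

**Lemma 1.** Consider a Poisson process of intensity at most $\rho$ in a box $Q$, where $\rho|Q|\le m^d$ and $m\ge2$. For $y\ge1$, with probability at least $1-Ce^{-y}$, every upper set satisfies
$$Z(U\cap Q)\le C(m^D+ym^{d/2}).$$
For $d=2$, replace $m^D$ by $m\log m$.

*Proof.* Assume $m$ is a power of two, and subdivide $Q$ dyadically. Each diagonal chain of level-$j$ cells contains at most one cell meeting both $U$ and $U^c$. So there are at most $d2^{jD}$ such boundary cells.

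The maximal cells inside $U$ at level $j$ are children of boundary cells. Their union has expected count at most $Cm^d2^{-j}$. Label the children of boundary cells successively as inside, outside or boundary. This shows that the union has at most $\exp(C2^{jD})$ possible values.

Apply (2) with $C'2^{jD}+y$ in place of $y$, and sum over $j\le\log_2m$. The same union bound gives $\sum(1+|\xi|)\le C(m^D+y)$ over the final boundary cells. ∎

## 3. Periodic models

Fix a lattice $\Lambda\subset\Pi$ with a fundamental cell containing $\mathbb B_4$. Take parameters
$$n^c\le m\le\ell\le n^C,\qquad\mu=m^{-2},\qquad W=m\log^{10}n,\qquad\kappa\ge0,\quad\kappa W\to0 .$$
Let $\mathbb T=\Pi/\ell\Lambda$, and put a Poisson process of intensity $e^{\kappa s}$ on $\mathbb T\times\mathbb R$. Upper sets in this cylinder are periodic upper sets. We use two kinds of *target* $\varphi:\mathbb T\to\mathbb R$.

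* **Flat model.** Here $\kappa=0$ and $\varphi=t+\varphi_0$, where $|\varphi_0|\le m$ and $\varphi_0$ has Lipschitz constant $o(1)$.
* **Curved model.** Here $\kappa>0$ and $\varphi=t$ is constant, with $\kappa t$ bounded.

Among upper sets with $\{s>\varphi+W\}\subset U\subset\{s>\varphi-W\}$, let $U[\varphi]$ be the smallest maximizer of
$$S_\varphi(U)=\sum_z\big(\xi_z+\mu(s-\varphi(x))\big)(1_U-1_{\{s>\varphi\}})(z).$$
Its height $u[\varphi]$ is nondecreasing in $\varphi$, by exchanging two maximizers for their union and intersection.

Let $\bar u[\varphi]$ be the average of $\mathbb Eu[\varphi]-\varphi$ over $\mathbb T$. In the curved model $\mathbb Eu[t]$ is constant in $x$. Put
$$\nu(\varphi)=|\mathbb T|^{-1}\,\mathbb E\sum_z(1_{\{s>\varphi\}}-1_{U[\varphi]})(z).$$

**Lemma 2.**

(i) Overwhelmingly, $|u[\varphi]-t|\le W/8$.

(ii) $|\bar u[\varphi]|=\tilde O(1+\kappa/\mu)$.

(iii) Let $d\ge3$ and $\kappa/\mu\to\infty$. There are $K,c,C>0$, depending only on $d$ and the error law, such that for large $n$ and $\kappa t\in[1,K-1]$,
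$$\nu(t)=e^{\kappa t}\bar u[t]+O(1+\kappa\,\mathbb E\|u[t]-t\|_\infty^2),\qquad\nu(t)\le C\kappa/\mu.$$
The average of $\nu(t)$ over integers $t$ in this range is at least $c\kappa/\mu$.

*Proof.* (i) Suppose the highest boundary point $p$ has height above $t+W/8$. Let $r=cm$ with $c$ small, and put $A=\{z\ge p-r\mathbf1\}\setminus U[\varphi]$. This set contains an open cube of side $r$ and lies in a cube of side $dr$. Adding it periodically is feasible.

The drift on $A$ is at least $\mu W/16$. By Lemma 1, applied to polynomially many fixed cubes, the total drift is at least $c'm^D\log^{10}n$, while the total noise is $O(m^D\log^4n)$. This contradicts optimality. The lowest point is treated symmetrically.

(ii), (iii) We take $d\ge3$. For $d=2$ the upper bounds acquire logarithmic factors, which suffices for (ii). All variables have polynomially bounded second moments, so exceptional events contribute negligibly to expectations.

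Put $\rho=e^{\kappa t}$. Partition $\mathbb T$ into $O(|\mathbb T|/m^D)$ cells of diameter at most $m$. Over each cell, a feasible boundary lies in a slab of height $3m$ chosen from a fixed grid. Apply Lemma 1 in that slab and (2) to the rest of the column. Uniformly over feasible $U$, the noise sum and the centred count of $1_U-1_{\{s>\varphi\}}$ are then at most $C\rho^{D/d}|\mathbb T|$ in absolute value. This proves the formula for $\nu$ in (iii), in both models and for every allowed $\kappa$.

The drift terms in $S_\varphi$ are nonpositive, so this also gives the upper bound in
$$c\rho^{D/d}|\mathbb T|\le e(t):=\mathbb E\max S_t\le C\rho^{D/d}|\mathbb T|.\tag{3}$$
For the lower bound, place $c\rho^{D/d}|\mathbb T|$ mutually incomparable cubes of side $\rho^{-1/d}$ along $\{s=t\}$. Take the complement of the lower set generated by these cubes and $\{s\le t-C\}$. Any collection of the cubes can be added to it. Add those with positive noise sum. Each cube gains a constant in expectation, and the total drift cost is $O(\mu|\mathbb T|)$. For large $n$, the constants in (3) do not depend on the bound on $\kappa t$.

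In the curved model, raising $t$ by one is equivalent to multiplying the intensity by $e^\kappa$. Thinning the denser process while keeping its optimizer gives $e(t)\ge e^{-\kappa}e(t+1)$. Adding independent points to the sparser process while keeping its optimizer gives $e(t+1)\ge e(t)-C\kappa\mu W^2|\mathbb T|$. Therefore
$$-\tilde O(\kappa)|\mathbb T|\le e(t+1)-e(t)\le C\kappa|\mathbb T|.$$
In the flat model, $e(\varphi)=\mathbb E\max S_\varphi$ is unchanged by adding constants.

By (i), $U[\varphi]$ is overwhelmingly feasible for $\varphi\pm1$. Evaluating $S_{\varphi\pm1}$ at this set gives
$$e(\varphi)-e(\varphi-1)-C\mu|\mathbb T|\le\mu|\mathbb T|\nu(\varphi)\le e(\varphi+1)-e(\varphi)+C\mu|\mathbb T|.$$
These bounds prove (ii) and the upper bound on $\nu$. Finally, choose $K$ so large that, by (3), $e$ increases by at least $|\mathbb T|$ across the stated range. Summing the left inequality over $t$ proves the last claim. ∎

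**Charts.** Let $R=d/\kappa$. For $w$ measured from a base point $(x_0,t)$, define
$$\Psi(w)_j=Re^{t/R}(e^{w_j/R}-1).$$
This is an order isomorphism onto an orthant, and it sends the intensity $e^{\kappa s}$ to Lebesgue measure. For $w=(x,s)$ with $|w|=o(R)$, the horizontal part and the height of $\Psi(w)$ are
$$e^{(t+s)/R}\Big(x+O\Big(\frac{|x|^2}R\Big)\Big),\qquad Re^{t/R}(e^{s/R}-1)+e^{(t+s)/R}\Big(\frac{|x|^2}{2dR}+O\Big(\frac{|x|^3}{R^2}\Big)\Big).\tag{4}$$
In the flat model the chart is a translation. In either model, inside one fundamental cell and the allowed window, the image of $U[\varphi]$ is a solution for a unit Poisson process. We extend that process independently to $\mathbb R^d$.

## 4. Correctors and regularity

In Sections 4 and 5, $d\ge3$. Fix a small $\varepsilon>0$ and set
$$\zeta=(5-d)_+/3,\qquad\gamma=\max(\zeta,\varepsilon)<1,\qquad\eta=\varepsilon\gamma/(20d).$$
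A pair $(\ell,H)$ of powers of two is *admissible* if $\ell\le n$ and
$$n^\varepsilon\ell^\gamma\le H\le n^{-\eta}\ell .$$
In *$(\ell,H)$ units*, horizontal lengths are divided by $\ell$, heights by $H$, and drifts by $H/\ell^2$.

Let $G_\delta(\ell,H)$ be the following event, stated in these units for the region $\mathbb B_2\times(-\delta^{-2},\delta^{-2})$.

* Every cube in the region with original side $\delta H$ meets $\omega$.
* There is $\mathsf c\in[\mathsf c_0,\mathsf c_1]$ such that every quadratic polynomial $q$ with coefficients bounded by $1/\delta$ has a *corrector*. This is a solution in the region whose height is within $\delta$ of $q$ on $\mathbb B_1$, and whose drift is within $\delta$ of $s-q(x)+\mathsf c\Delta q$.

The constants $0<\mathsf c_0<\mathsf c_1$ depend only on those in Lemma 2(iii). They are specified in Section 5.

**Proposition 3.** For every sufficiently small $\delta$, all large $n$ and all admissible pairs, a unit Poisson process satisfies
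$$\mathbb P(G_\delta(\ell,H)^c)\le\pi_n(\ell):=n^{(5d+3)\log_2\ell}e^{-\log^3n}.$$

The bound is smaller than every power of $1/n$. The proof needs two deterministic lemmas.

**Lemma 4.** Let configurations $\omega_k$ satisfy $G_{\delta_k}$ at admissible pairs, with $\delta_k\to0$ and constants $\mathsf c_k\to\mathsf c$. Work in the corresponding units. Let $q$ be quadratic and $|x_0|<1$. Let $U_k$ be solutions in a fixed neighbourhood of $(x_0,q(x_0))$, with drifts converging uniformly there to a continuous $g$.

If $u_k\le q+o(1)$ near $x_0$ and $u_k(x_k)\to q(x_0)$ for some $x_k\to x_0$, then $g(x_0,q(x_0))\le\mathsf c\Delta q$. The statement with both inequalities reversed also holds.

*Proof.* For small $\sigma$, compare $U_k$ with the corrector of $q+\sigma(|x-x_0|^2-\sigma^2/2)$ on the ball of radius $\sigma$ about $x_0$. For large $k$ the comparison set meets $\omega_k$ and lies within $O(\sigma)$ of $(x_0,q(x_0))$. The corrector's drift there is $\mathsf c\Delta q+O(\sigma)$. Let $k\to\infty$, then $\sigma\to0$. ∎

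A *frame* is a map $z\mapsto\operatorname{diag}(e^{b_j})(z-z_0)$, where $z_0\in\mathbb Z^d$, $|z_0|\le n^2$, $b\in\Pi\cap n^{-2}\mathbb Z^d$ and $|b|\le1$. There are at most $n^{5d}$ frames, and each preserves order and volume. Call $\omega$ *regular below $\ell$* if its image in every frame satisfies $G_\delta(\ell',H')$ for all admissible pairs with $\ell'<\ell$.

**Lemma 5.** The following holds for all sufficiently small $\delta$ and large $n$. Let $(\ell,H)$ be admissible, let $H\le B\le n^{3/2}$, and let $\omega$ be regular below $\ell$. Let $U$ be a solution in $\{|x|<\ell,\ |s-u(x)|<\ell\}$. Suppose that $|u|\le B$ and $|g|\le\ell^{-2}(B+|s|)\log n$ there. Then
$$|u(x)-u(y)|\le2n^{5η}B\,(|x-y|/\ell)^\gamma\qquad(x,y\in\mathbb B_{\ell/2}).$$

*Proof.* Suppose this fails along a sequence with $\delta\to0$ and $n\to\infty$.

*Blow-up.* Put $d_{xy}=\ell-\max(|x|,|y|)$ and
$$[u]=\sup_{x,y\in\mathbb B_\ell}|u(x)-u(y)|\,(d_{xy}/|x-y|)^\gamma.$$
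This is finite and exceeds $n^{5\eta}B$. Choose $x,y$ achieving at least half the supremum, and set $r=|x-y|$ and $h=|u(x)-u(y)|$. Then
$$\tfrac12n^{5\eta}B(r/\ell)^\gamma\le h\le\min(r,2B),\qquad r/d_{xy}\to0.\tag{5}$$
Along a subsequence, $h/r\to\theta\in[0,1]$, and $(u(x+r\,\cdot)-u(x))/h$ converges locally uniformly to a nonconstant, globally $\gamma$-Hölder function $w$ on $\Pi$.

*The equation for $w$.* For small $p\in\Pi$, let $T_p$ be the determinant-one multiple of $\operatorname{diag}(1-dp_j)$. It maps the plane $s=p\cdot x$ onto $\Pi$, by an invertible linear map $x\mapsto L_px$. The matrix $A(p)=L_p^{-1}L_p^{-\top}$ is positive definite and continuous in $p$. We claim that, in the viscosity sense,
$$\operatorname{tr}\big(A(\theta\nabla w)\nabla^2w\big)=0\quad\text{where }|\nabla w|<p_0,\tag{6}$$
for a small constant $p_0=p_0(d)$.

Let $q$ be quadratic, and let $w-q$ have a strict local maximum at $y_0$, with $|\nabla q(y_0)|<p_0$. Undo the scaling. A vertical translate of the graph of $q$ then touches $u$ from above, with slope tending to $p=\theta\nabla q(y_0)$.

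Choose powers of two $\ell'\asymp n^{-2\eta}r$ and $H'\asymp n^{-4\eta}h$. By (5) they are admissible, and $\ell'<\ell$. Take a frame centred within $O(1)$ of the contact point that makes the tangent plane horizontal up to $O(n^{-2})$.

Since $H'/\ell'^2\asymp h/r^2$, the touching surface converges in $(\ell',H')$ units, along a subsequence, to the graph of a quadratic form. Its Laplacian is a positive multiple of $\operatorname{tr}(A(p)\nabla^2q)$. By (5), the rescaled drift near the contact point is
$$O(r^2h^{-1}\ell^{-2}B\log n)=O(n^{-5\eta}\log n).$$
Lemma 4 gives $\operatorname{tr}(A(p)\nabla^2q)\ge0$. Minima are symmetric, so (6) holds.

*The function $w$ is constant.* We use the Ishii–Lions argument [14]. Take $\gamma<\gamma'<1$ and $\chi(r)=\sigma((1+r)^{\gamma'}-1)$. For small $\sigma<p_0$,
$$\sup_{y,y'}\{w(y)-w(y')-\chi(|y-y'|)\}>0.$$
Maximizing sequences have $|y-y'|$ bounded. Replace $w$ by a limit of its translates, minus constants. This preserves (6), and the supremum is now attained at some $y\ne y'$.

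Let $e=(y-y')/|y-y'|$. The theorem of sums [6, Theorem 3.2] gives a limiting superjet $(\chi'e,X)$ at $y$ and a limiting subjet $(\chi'e,Y)$ at $y'$ with $X\le Y$. Since $\chi''<0$, they can be chosen with $e^\top(X-Y)e<0$. Thus $\operatorname{tr}(A(\theta\chi'e)(X-Y))<0$, contradicting (6). ∎

## 5. Proof of Proposition 3

Fix $\delta$ as in Lemma 5. Suppose the proposition fails for infinitely many $n$. For each such $n$ choose a failing pair $(\ell,H)$ with $\ell$ minimal.

Call an event *likely* if its failure probability is $o(\pi_n(\ell))$. Overwhelming events are likely. By minimality and a union bound, it is likely that any $n$ prescribed unit Poisson processes are all regular below $\ell$.

We use the following models from Section 3, where $\lambda,k\in\mathbb N$ and the smooth $\Lambda$-periodic function $\psi$ are fixed:

* flat, with $\mu=\lambda\ell^{-2}$ and $\varphi=t+H\psi(\cdot/\ell)$;
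* curved, with $\mu=\ell^{-2}$, $\kappa=kH/\ell^2$ and $\kappa t\in[0,K]$.

Lemma 2(ii) and monotonicity in the target give
$$\|\mathbb Eu[\varphi]-t\|_\infty=\tilde O(H).\tag{7}$$

### Step 1. Thin blocks give pointwise concentration

Let $n^\eta H\le B\le W/4$ and $b=n^{-2\eta}B$. Suppose it is likely that $|u[\varphi+\tau]-t|\le B$ for $\tau=\pm b$, and hence for all $|\tau|\le b$. We show that it is likely that
$$\mathbb Eu[\varphi-b]-5b\le u[\varphi]\le\mathbb Eu[\varphi+b]+5b.\tag{8}$$

Put $r=\ell n^{-8\eta/\gamma}$. Partition $\mathbb T$ into at most $n$ cells $Q$ of diameter at most $r$ and area of order $r^D$. Apply Lemma 5, with $CB$ in place of $B$, in a chart based over each cell. Its hypotheses follow from (4). It is therefore likely that $u[\varphi]$ and $u[\varphi\pm b]$ oscillate on every cell by at most
$$Cn^{-3\eta}B+CH(r/\ell)^2\le b.$$

Let $\hat y$ be the isotonic fit of $y_z=\xi_z+\mu(s-\varphi(x))$ on the points of $\mathbb T\times[t-2B,t+2B]$. Define the one-sided block statistic
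$$\mathcal Y_Q=\sum_{z\in Q\times[t-2B,t+2B]}\frac1b\int_0^b1\{\hat y_z\le\mu\tau\}\,d\tau.$$
Each summand is $(\mu b)^{-1}$-Lipschitz in $\hat y_z$.

Divide the slab into $O(\ell^DB)$ pieces of volume at most one. Delete the contents of any piece whose count or largest absolute mark exceeds $\log^5n$. Overwhelmingly nothing is deleted. After this truncation, the $\ell_1$ bound of Section 2 shows that resampling one piece changes $\mathcal Y_Q$ by $\tilde O(1/(\mu b))$. McDiarmid's inequality gives a deterministic $y_Q$ such that, overwhelmingly,
$$|\mathcal Y_Q-y_Q|\le\tilde O\Big(\frac{\sqrt{\ell^DB}}{\mu b}\Big)=o(r^Db).\tag{9}$$
The last equality is where the exponent enters. The ratio of the middle term to $r^Db$ is
$$\tilde O\big(n^{4\eta+8\eta D/\gamma}\,\ell^{(4-D)/2}B^{-3/2}\big),$$
which tends to zero because $B\ge n^\varepsilon\ell^{(4-D)/3}$.

On our likely event, $U[\varphi+\tau]$ agrees with $\{\hat y>\mu\tau\}$ on the points of the slab. Indeed, every upper set of those points extends to a feasible set that agrees with $U[\varphi+\tau]$ outside the slab.

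Let $\Phi(h)=|Q|\int_{t-2B}^he^{\kappa s}ds$. By (2), the count of $Q\times[t-2B,h]$ is $\Phi(h)+o(r^Db)$, uniformly for $|h-t|\le2B$. Monotonicity in $\tau$ and (9) give
$$\Phi(\min_Qu[\varphi])-o(r^Db)\le y_Q\le\Phi(\max_Qu[\varphi+b])+o(r^Db).$$
Put $h_Q=\Phi^{-1}(y_Q)$. Since $\Phi'\asymp r^D$, we obtain $u[\varphi]\le h_Q+2b$ and $u[\varphi+b]\ge h_Q-2b$ on $Q$. Taking expectations in the second inequality proves the upper bound in (8). The pair $(\varphi-b,\varphi)$ gives the lower bound.

Now iterate with $B_j=\max(n^{-j\eta}W/4,\ n^\eta H)$. Lemma 2(i) gives $|u[\varphi]-t|\le B_0/2$. By (7) and (8), the bound $B_j/2$ at the levels $t\pm b$ implies the bound $B_{j+1}/2$ at level $t$. There are boundedly many steps, and they shrink the range of $t$ by $O(W)$.

We conclude that (8) is likely with $b=n^{-\eta}H$. In the curved model this holds uniformly for $\kappa t\in[1,K-1]$.

### Step 2. Deterministic limits

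Work in $(\ell,H)$ units. Call a pair $(u,h)$ of continuous functions *attainable* near a point if the following holds on some ball about that point. There are deterministic drifts $g_n$ converging uniformly, on a neighbourhood of the graph of $u$, to a continuous $g$ with $h(x)=g(x,u(x))$. With probability tending to one, a unit Poisson process has a solution in that neighbourhood with drift $g_n$ and height $u+o(1)$ uniformly on the ball.

We pass to one subsequence along which the two families below are attainable.

*Periodic pairs.* In the flat model, the map $\psi\mapsto H^{-1}\mathbb Eu[H\psi(\cdot/\ell)](\ell\,\cdot)$ is monotone and commutes with translations and with adding constants. It is therefore a contraction in the supremum norm and does not increase Lipschitz constants. A diagonal argument gives uniform limits $u^{\lambda,\psi}$ for all $\lambda$ and $\psi$.

By (8), $(u^{\lambda,\psi},\lambda(u^{\lambda,\psi}-\psi))$ is attainable near every point. By Lemma 2(ii),
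$$\int_{\Pi/\Lambda}(u^{\lambda,\psi}-\psi)=0.\tag{10}$$

*Paraboloids.* In the curved model, (7) and (8) make the error term in Lemma 2(iii) equal to $o(H)$. Hence a fixed positive fraction of the integers $t$ in that range satisfy $ckH\le\bar u[t]\le CkH$.

The function $t\mapsto\mathbb Eu[t]$ is nondecreasing and equals $t+\tilde O(H)$. So the average of $\mathbb Eu[t+b]-\mathbb Eu[t-b]$ over the range is $O(b)$. By Markov's inequality, this difference is $O(b)$ for one of the integers just found. For that $t$, (8) gives $u[t]=t+\bar u[t]+o(H)$.

Apply the chart (4), translate vertically and pass to a subsequence. For each $k$ we obtain an attainable pair
$$(k_1|x|^2/2,\ k_2),\qquad k_1,k_2\in[c_*k,C_*k],\tag{11}$$
where $c_*,C_*$ depend only on the constants in Lemma 2(iii).

The reflection $z\mapsto-z$, $\xi\mapsto-\xi$, combined with complementing upper sets, preserves $G_\delta$. The same argument therefore gives pairs $(-k_1'|x|^2/2,-k_2')$ with $k_1',k_2'\asymp k$.

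*Invariance.* Attainability is preserved by horizontal and vertical translations and by coordinate permutations. It is also preserved by adding a linear function to $u$. Indeed, for $p\in\Pi$ the map $\operatorname{diag}(e^{dp_jH/\ell})$ preserves order and volume. In our units it converges to $(x,s)\mapsto(x,s+p\cdot x)$.

*Comparison.* If $(u,h)$ and $(u',h')$ are attainable and $u-u'$ has a strict local maximum at $x_0$, then $h(x_0)\le h'(x_0)$. To see this, translate $u'$ vertically so that the maximum is a small positive number. Apply the comparison principle on a small ball, then let that number tend to zero.

### Step 3. The limiting operator is a Laplacian

For a symmetric operator $M$ on $\Pi$, let $F(M)$ be the infimum of $h(x_0)$ over all attainable pairs and points $x_0$ at which a quadratic with Hessian $M$ touches $u$ from below. Then $F$ is nondecreasing and permutation invariant.

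By invariance and comparison, for every attainable pair, every smooth $\psi$ and every $\sigma>0$,
$$\begin{aligned}h&\le F(\nabla^2\psi+\sigma I)&&\text{at local maxima of }u-\psi,\\h&\ge F(\nabla^2\psi-\sigma I)&&\text{at local minima of }u-\psi.\end{aligned}\tag{12}$$
The paraboloids give $|F(M)|\le C(1+|M|)$.

The semicontinuous envelopes of $F$ are $F^\pm(M)=\lim_{\sigma\downarrow0}F(M\pm\sigma I)$. They agree almost everywhere, because $F$ is monotone on lines parallel to $I$.

Put $h_\lambda=\lambda(u^{\lambda,\psi}-\psi)$. Applying (12) at global extrema shows that $h_\lambda$ is bounded uniformly in $\lambda$. Hence $u^{\lambda,\psi}-\psi-\sigma|x-x_0|^2$ has a maximizer $x_\lambda\to x_0$ as $\lambda\to\infty$, and $h_\lambda(x_0)\le h_\lambda(x_\lambda)$. By (12),
$$\limsup_\lambda h_\lambda(x_0)\le F^+(\nabla^2\psi(x_0)).$$
The symmetric lower bound also holds. Equation (10) and Fatou's lemma now give
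$$\int F^-(\nabla^2\psi)\le0\le\int F^+(\nabla^2\psi)\quad\text{for every smooth periodic }\psi.\tag{13}$$

We show that (13) forces $F$ to be affine. Choose dual lattice vectors $e_j$ such that the $e_j\otimes e_j$ form a basis of the symmetric operators. Apply (13) to
$$\psi-\sigma\sum_j(2\pi i^j)^{-2}\cos(2\pi i^je_j\cdot x),$$
and let the integer $i$ tend to infinity. By Weyl's criterion, $x$ and the phases become independent and uniform. The random matrix $\Xi=\sum_j\cos(\vartheta_j)\,e_j\otimes e_j$, with independent uniform phases $\vartheta_j$, is bounded and has a density. So $F_\sigma(M)=\mathbb EF(M+\sigma\Xi)$ is continuous, and
$$\int F_\sigma(\nabla^2\psi)=0\quad\text{for every smooth periodic }\psi.$$

Take $\psi$ with Hessian $M$ on a ball. Add $\chi(x)i^{-2}w(ie\cdot x)$, where $e\in\Pi$, $\chi$ is a cutoff in the ball, and $w$ is smooth and 1-periodic. Let $i\to\infty$, and then let $\chi$ increase to the indicator of the ball. We obtain
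$$\int_0^1F_\sigma(M+w''(t)\,e\otimes e)\,dt=F_\sigma(M).$$
The law of $w''$ can approximate any centred two-point law. Hence $F_\sigma$ is affine in each direction $e\otimes e$.

In the basis $e_j\otimes e_j$, the function $F_\sigma$ is thus a polynomial. It has linear growth, so it is affine. Letting $\sigma\to0$ shows that $F$ is affine almost everywhere, and then everywhere by monotonicity.

The permutation group acts irreducibly on $\Pi$, and (13) gives $F(0)=0$. Therefore $F(M)=\mathsf c\operatorname{tr}M$. By (11) and (12), $\mathsf c=k_2/(Dk_1)$. We accordingly define $\mathsf c_0=c_*/(DC_*)$ and $\mathsf c_1=C_*/(Dc_*)$.

### Step 4. Conclusion

Given a quadratic $q$, choose a smooth periodic $w$ equal to $q$ on $\mathbb B_2$, and put $\psi=w-\mathsf c\Delta w$. Applying (12) at the extrema of $u^{1,\psi}-w$ gives $u^{1,\psi}=w$.

By (8), it is likely that the corresponding flat model has height $w+o(1)$. Its drift over $\mathbb B_2$ is exactly $s-q+\mathsf c\Delta q$. A fixed finite net of quadratics therefore supplies all the required correctors. The condition on cubes holds overwhelmingly because $H\ge n^\varepsilon$.

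So $G_\delta(\ell,H)$ is likely along our subsequence, contradicting the choice of $(\ell,H)$. ∎

## 6. Proof of the theorem

Assume $f(x_*)=0$. Put $N=n^{1/d}$ and change variables to
$$z_j=Na_j(x_j-x_{*j})\big/\big(\textstyle\prod_ia_i\big)^{1/d}.$$
The domain becomes a box $\mathcal D$ of volume $n$, and
$$f(z)=\mu s+O((|z|/N)^\beta),\qquad\mu\asymp1/N.$$
The sample is a unit Poisson process on $\mathcal D$, conditioned on an event of probability at least $cn^{-1/2}$. So superpolynomial probability bounds transfer to it.

Let $U_t$ be the upper set generated by $\{\hat f>t\}$, and let $u_t$ be its height. It is a solution inside $\mathcal D$ with drift $f-t$.

### Part (a)

*A first block bound.* Let $|z|\le cN$ and $r=\sqrt N$. Choose $p\in\mathbb Z^d$ between $z+r\mathbf1$ and $z+(r+1)\mathbf1$. If $z\in U_t$, the set $A=U_t\cap\mathcal D\cap\{z'\le p\}$ can be removed from $U_t$, and $|A|\ge r^d$. Optimality gives
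$$t\le f(p)+(\#A)^{-1}\textstyle\sum_A\xi.$$

As in [8], split each coordinate of $p-z'$ dyadically, starting with the interval $[0,n^{-d}]$. This covers $A$ by $O(\log^dn)$ boxes. Each box that meets $A$ has volume at most $|A|$, because $z'\in A$ implies $[z',p]\subset A$. Lemma 1 gives $Z(A)=\tilde O(|A|^{1-1/d})$, so the noise average is $\tilde O(1/r)$.

Together with the symmetric argument, this shows that overwhelmingly
$$|\hat f(z)-\mu s|\le\tilde O(N^{-1/2})+C(|z|/N)^\beta\qquad(|z|\le cN).\tag{14}$$
This proves the pointwise claim for $d=2$.

*Improvement.* Take $\varepsilon$ small and a power of two $\ell\asymp n^\varepsilon\sqrt N$. Put
$$H_*=\max(n^\varepsilon\ell^\gamma,\ n^{3\varepsilon}N^{1-\beta/2})\quad(d\ge3),\qquad H_*=n^\varepsilon\sqrt N\quad(d=2).$$
We claim that, outside an event of superpolynomially small probability,
$$|u_{\mu\tau}-\tau|\le2H_*\ \text{ on }\mathbb B_\ell\qquad(|\tau|\le\sqrt N).\tag{15}$$

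For $|z|\le C\ell\log^2n$ we have $f=\mu(s+o(H_*))$. By (14), $|u_{\mu\tau}-\tau|=\tilde O(\sqrt N)$ on $\mathbb B_{\ell\log^2n}$. This proves (15) for $d=2$.

For $d\ge3$, Proposition 3 lets us assume $G_\delta(\ell,H)$ at every lattice centre in this region and every admissible $H$. Suppose $|u_{\mu\tau}-\tau|\le H$ on a ball, where $H\in[2H_*,n^{-\eta}\ell]$ is a power of two. We show that the bound improves to $H/2$ at distance $2\ell$ from the boundary of the ball.

Suppose $u_{\mu\tau}(x)-\tau>H/2$ at such a point. Centre at a lattice point nearest to $(x,\tau)$ and use $(\ell,H)$ units. Compare on $\mathbb B_{1/2}$ with the corrector of $\frac14+4|x|^2$. The comparison set contains a data point and lies in $\{1/8\le s\le2\}$. There the corrector's drift is bounded, while the drift of $U_{\mu\tau}$ is $\mu\ell^2(s+o(1))\to\infty$. This contradicts the comparison principle. The other sign is symmetric.

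After $O(\log n)$ halvings we obtain (15). Taking $\tau=\pm3H_*$ gives
$$|\hat f(0)|\le3\mu H_*\le n^{O(\varepsilon)}\max(N^{\zeta/2-1},N^{-\beta/2})=n^{-\alpha+O(\varepsilon)}.$$
The uniform statement follows from a union bound over a grid of mesh $1/n$ and monotonicity.

### Part (b)

We may take $\varepsilon'$ small, and we choose $\varepsilon$ much smaller than $\varepsilon'$. Put
$$h=N^{(5-d)/6},\qquad b=n^{-\varepsilon'/2}h,\qquad\sigma_0=n^\varepsilon b,\qquad R=N/b.$$
The assumption on $\beta$ gives $N^{1-\beta/2}=o(b)$ and $H_*=O(n^{3\varepsilon}h)$. Also $n^{\varepsilon'/2}\sqrt N\le R=o(N)$. Since $\mu h\asymp n^{-\alpha}$, it suffices to show that $\mathbb P(|\hat f(0)|<\mu b)\to0$.

*An undetectable shift.* For $\sigma\in[0,\sigma_0]$, subtract $\mu\sigma$ from the responses in the thin block
$$P=\{|z|\le\ell,\ |s|\le4H_*\}.$$
Call the new fit $\hat f^\sigma$ and its level sets $U_t^\sigma$. We have $\mu^2\sigma_0^2|P|=n^{-\varepsilon'+O(\varepsilon)}\to0$. As the errors are Gaussian, the law of the data changes by $o(1)$ in total variation.

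Let $|t|\le\mu b$. Shifting on the whole ball $\{|z|\le\ell\}$ gives the same level set at $t$. Indeed, both level sets lie between $U_{t+\mu\sigma}$ and $U_t$. By (15), the two objectives differ by a constant on sets in that interval. Hence $U_t^\sigma$ is a solution with drift
$$g=f-t-\mu\sigma1_{\{|z|\le\ell\}}.$$

*Barriers.* Couple the sample with a unit Poisson process so that they agree on $\{|z|\le C'R\}$ with probability $1-o(1)$. This is possible because that ball has volume $o(n)$.

Use this process to build the curved model with our $\mu$, with $\kappa=d/R$, with target $0$, and with period a large multiple of $R$. Place the origin of its chart at $\tau\mathbf1$. This gives an upper set $V_\tau^+$ contained in $\tau\mathbf1+(-R,\infty)^d$. Its drift is
$$\frac{\mu R}d\sum_j\log\Big(1+\frac{z_j-\tau}R\Big)\le\mu\Big(s-\tau-\frac{c|z-\tau\mathbf1|^2}R\Big)\qquad(|z|\le CR).$$
Reflection gives $V_\tau^-$, whose drift is at least $\mu(s-\tau+c|z-\tau\mathbf1|^2/R)$. Let $v_\tau^\pm$ be their heights at $x=0$. Lemma 2 and (4) give $\mathbb Ev_\tau^\pm=\tau+\tilde O(b)$.

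We claim that on the data points
$$V^+_{\sigma+3b}\subset U_t^\sigma\subset V^-_{\sigma-3b}.\tag{16}$$
For $|\tau|\le2\sigma_0$, (14) shows that $U_t^\sigma$ contains each point obtained from $(\tau-R)\mathbf1$ by raising one coordinate by a fixed large multiple of $R$. Thus $V_\tau^+\setminus U_t^\sigma$ lies within $O(R)$ of the origin. Its preimage under the chart has coordinates at most $CR$ and height at least $-W/8$. So it is relatively compact in one fundamental cell. It also lies inside the allowed window, since by (14) a point of $U_t^{\sigma}$'s complement there has chart height $\tilde O(\sqrt N)$. (If necessary, enlarge the fixed power of $\log n$ in $W$; Lemma 2 is unaffected.) The reflected statements hold for $U_t^\sigma\setminus V_\tau^-$.

The inequality $|z|^\beta N^{1-\beta}\le N^{1-\beta/2}(1+|z|^2/N)$ gives
$$|f-\mu s|\le o(\mu)\,(b+|z-\tau\mathbf1|^2/R).$$
Moreover $|z-\tau\mathbf1|^2/R\gg\sigma_0$ when $|z|>\ell$. So $g$ is strictly larger than the drift of $V^+_{\sigma+3b}$ and strictly smaller than that of $V^-_{\sigma-3b}$. The comparison principle proves (16).

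*Anticoncentration.* Overwhelmingly, every cube of side $b$ in the region contains a point. So by (16), $|\hat f^\sigma(0)|<\mu b$ implies $v^+_{\sigma+3b}\ge-b$ and $v^-_{\sigma-3b}\le b$. Translation invariance of the Poisson process gives, uniformly in $\sigma$,
$$\mathbb P(|\hat f(0)|<\mu b)\le\mathbb P(v^-_{-3b}-b\le-\sigma\le v^+_{3b}+b)+o(1).$$

Inclusion (16), applied to Poisson data with $\sigma=0$, shows that $v^+_{3b}-v^-_{-3b}+2b\ge0$ overwhelmingly. Averaging over $\sigma\in[0,\sigma_0]$ therefore bounds the probability by
$$\sigma_0^{-1}\,\mathbb E(v^+_{3b}-v^-_{-3b}+2b)+o(1)=\tilde O(n^{-\varepsilon})+o(1)\to0.$$

### Part (c)

Here $d\ge3$. In the original coordinates take
$$f(x)=\sum_j(x_j-x_{*j})-c|x-x_*|^\beta,$$
with $c>0$ small enough that $f$ is increasing. Choose powers of two $\ell_1\asymp\sqrt N$ and $H_1\asymp N^{1-\beta/2}$. They are admissible for small $\varepsilon$, and we work in $(\ell_1,H_1)$ units.

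Let $t=-n^{-\alpha-\varepsilon'}$. Along a subsequence, the drift $f-t$ converges locally uniformly to $b_1s-b_2|x|^\beta$, with $b_1,b_2>0$. The function $f$ lies below its linear part. Order preservation and (15) for that linear function give $u_t\ge-o(1)$ on $\mathbb B_1$, with probability tending to one.

Suppose $\mathbb P(\hat f(0)>t)$ does not tend to zero. By Proposition 3 we can choose a sequence of configurations satisfying $u_t(0)\le0$, $u_t\ge-o(1)$ on $\mathbb B_1$, and $G_\delta(\ell_1,H_1)$ with $\delta\to0$.

Let $w(x)=\liminf_{n\to\infty,\,x'\to x}u_t(x')$ along this sequence. Then $w\ge0$ and $w(0)=0$. By Lemma 4, $w$ is a viscosity supersolution:
$$\mathsf c\Delta w\le b_1w-b_2|x|^\beta .$$
The strong minimum principle for $\mathsf c\Delta-b_1$ gives $w\equiv0$ in $\mathbb B_1$. This violates the inequality at any $x\neq0$. Hence $\hat f(0)\le t$ with probability tending to one.

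### Part (d)

Use the original coordinates. By (a), we may assume that $|\hat f-f|\le n^{-1/d+\varepsilon}$ on the ball. By a second-moment calculation, with probability tending to one, at least $cn$ design points in the concentric half-ball have $|\xi_i|\ge c$ and no other design point within distance $n^{-1/d}$.

For each such point, $\hat\theta_i\ne Y_i$. So some comparable design point $X_j$ has the same fitted value, since otherwise $\hat\theta_i$ could be moved towards $Y_i$.

The fit is constant on the segment from $X_i$ to $X_j$. Inside the ball, $f$ changes along this segment at a rate bounded below. The uniform error bound therefore forces $|X_i-X_j|\le Cn^{-1/d+\varepsilon}$. Also $|f(X_i)-f(X_j)|\ge cn^{-1/d}$, so one of the two errors is at least $cn^{-1/d}/2$.

The selected points are $n^{-1/d}$-separated, so each design point lies in $O(n^{d\varepsilon})$ of these pairs. The average error is thus at least $cn^{-1/d-d\varepsilon}$. Taking $\varepsilon<\varepsilon'/d$ completes the proof. ∎
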